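\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lb}{\mathcal L^{\bullet}}
\newcommand{\cP}{\mathcal P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ab}{\mathbb A}
\newcommand{\Hr}{H_{\mathrm{rat}}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\db}{\bar\partial}

\title{Rational curves and the cohomology of arc spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\textbf{Résumé:}\end{center}
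On calcule la cohomologie étale du schéma des arcs non dégénérés d'une variété complexe $X$. C'est celle de l'espace des applications rationnelles de la droite vers les fibres d'une résolution. Lorsque $X$ est à singularités klt, on montre qu'elle coïncide avec la cohomologie de $X$.

\medskip
\begin{center}\textbf{Abstract:}\end{center}
We compute the étale cohomology of the scheme of non-degenerate arcs of a complex variety $X$. It is the cohomology of the space of rational maps from the line to the fibres of a resolution. When $X$ has klt singularities, we prove that it equals the cohomology of $X$. For the cone over a projective manifold $V$ it depends only on the maximal rationally connected quotient of $V$. It is trivial exactly when $V$ is rationally connected, and it is infinite in degree three when $V$ is a K3 surface.

\tableofcontents

\section*{Introduction}
\subsection{Main statements}
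We work over $\CC$, with coefficients in $\Lambda=\ZZ/\ell$ for a prime $\ell$. Let $X$ be a variety and $\cL X$ its arc scheme. Rescaling the parameter contracts $\cL X$ onto $X$. This contraction does not preserve the open subscheme
\[
\Lb X=\cL X\setminus\cL(X_{\rm sing})
\]
of non-degenerate arcs, which is where the theorem of Grinberg, Kazhdan and Drinfeld \cite{GK,Dr} applies. The scheme $\Lb X$ is the union of the quasi-compact open sets $\cL X^{\le d}$ of arcs with contact at most $d$ with the singular locus. Bouthier \cite{B} proved that the groups $H^i(\cL X^{\le d},\Lambda)$ are finite. We determine their limit $H^i(\Lb X,\Lambda)$.

The answer involves rational curves. For a closed subscheme $Y\subset X\times\PP^N$, let $P_e(Y/X)$ be the scheme of finite type of pairs $(x,\phi)$, where $x\in X$ and $\phi$ is a non-zero vector of $N+1$ polynomials of degree at most $e$ that defines a rational map $\ab^1\dashrightarrow Y_x$. A variety is of \emph{klt type} if it is covered by open sets $U$ carrying an effective $\QQ$-divisor $B$ with $(U,B)$ klt. We denote a sheaf and its pull-backs by the same letter.

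\begin{mainthm}\label{A}
Let $X$ be a quasi-projective variety. Let $f:Y\to X$ be projective and birational with $Y$ of klt type, for instance a resolution. For every constructible sheaf $F$ of $\Lambda$-modules on $X$,
\[
H^i(\Lb X,F)\simeq\varprojlim_e H^i(P_e(Y/X),F).
\]
If $f$ contracts no rational curve, these groups are $H^i(Y,F)$.
\end{mainthm}

The case $Y=X$ is the main application.

\begin{mainthm}\label{Bk}
Let $X$ be a variety of klt type. For every constructible sheaf $F$ of $\Lambda$-modules on $X$, the pull-back $H^i(X,F)\to H^i(\Lb X,F)$ is bijective for all $i$.
\end{mainthm}

This covers all canonical, quotient and toric singularities. Together with Bouthier's finiteness theorem, it says the following. For $d$ large, $H^i(X,\Lambda)$ injects into $H^i(\cL X^{\le d},\Lambda)$, and its image consists of the classes that extend to $\cL X^{\le d'}$ for $d'\gg d$. For other singularities the answer is different, as cones show.

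\begin{mainthm}\label{C}
Let $V\subset\PP^N$ be a smooth projective variety and $\widehat V$ its affine cone.
\begin{enumerate}
\item The groups $H^i(\Lb\widehat V,\Lambda)$ depend only on the birational class of the maximal rationally connected quotient of $V$.
\item They vanish for all $i>0$ if and only if $V$ is rationally connected.
\item If $V$ is a K3 surface, then $H^3(\Lb\widehat V,\Lambda)$ is infinite.
\end{enumerate}
\end{mainthm}

\subsection{Link with the Nash problem and with spaces of rational maps}
Nash \cite{Na} asked what the arc space knows about resolutions, at the level of irreducible components. Non-uniruled exceptional divisors and terminal valuations give such components \cite{LR,dFD}. Kollár and Némethi \cite{KN} studied the connected components of spaces of holomorphic arcs. Theorem~\ref{A} answers the cohomological form of the question: non-degenerate arcs see a resolution modulo its exceptional rational curves.

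For local complete intersections with rational singularities, Theorem~\ref{Bk} can be approached through the local Lefschetz theorem, because the jet schemes are again local complete intersections \cite{Mu}. This fails for general klt singularities. Recent work on their arcs concerns other invariants, such as derived structures \cite{DMO} and minimal log discrepancies \cite{La}. I know of no earlier computation of $H^*(\Lb X,\Lambda)$ for them.

The schemes $P_e$ are Drinfeld's quasi-map models for the spaces of rational maps of the geometric Langlands program \cite{Bar}. Gaitsgory \cite{Ga} proved that these spaces are acyclic for targets covered by open subsets of affine space. We need the same statement for smooth rationally connected targets (Theorem~\ref{smooth}). A proof is included, and I claim no priority for this ingredient. It adapts the gluing method of Taubes and Donaldson \cite{Ta,Don}, which Gournay \cite{Go} carried over to holomorphic curves. It also uses the sprays of Oka theory \cite{Fo} and an argument in the spirit of Segal's scanning \cite{Se}.

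The passage to singular fibres follows the strategy by which de Fernex, Kollár and Xu \cite{dFKX} contract the dual complex of a klt singularity. It uses the Kollár components of \cite{HX,Xu}.

\medskip
The paper is organized as follows. Section~1 proves a moving lemma for arcs and uses Braden's theorem to replace power series by polynomials. Section~2 studies the schemes $P_e$ and reduces questions about a morphism to its fibres over points and rational curves. Section~3 proves the acyclicity theorem for rationally connected fibrations. Section~4 deduces the three theorems.

\section{General position and hyperbolic localization}
\subsection{Reminders on arc spaces}
Varieties are integral and separated. Étale cohomology ignores nilpotents, so we pass to reduced schemes without comment. The arc scheme $\cL Z$ is the limit of the jet schemes $\cL_mZ$, with affine transition maps. For $U$ open in $Z$, put
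\[
\cL^UZ=\cL Z\setminus\cL(Z\setminus U).
\]
Its points are the arcs whose generic point lies in $U$.

\begin{lem}\label{purity}
Let $S$ be a $\CC$-scheme and $F$ a sheaf of $\Lambda$-modules on $S$. Let $\Omega\subset\ab^r_S$ be an open set whose complement has codimension at least $c$ in every fibre. Then $H^i(S,F)\to H^i(\Omega,F)$ is bijective for $i\le 2c-2$.
\end{lem}
\begin{proof}
Let $p:\ab^r_S\to S$ be the projection and $\iota$ the inclusion of the complement of $\Omega$. By homotopy invariance it suffices to show that $\iota^!p^*F$ lies in degrees $\ge2c$. We may assume $S$ affine. By Poincaré duality, $\iota^!p^*F=(p\iota)^!F(-r)[-2r]$. The fibres of $p\iota$ have dimension at most $r-c$, so $(p\iota)^!F$ lies in degrees $\ge-2(r-c)$ \cite[XVIII, 3.1--3.2]{SGA4}.
\end{proof}

\subsection{Moving arcs}
\begin{prop}\label{move}
Let $Z$ be an affine variety and $F$ a sheaf of $\Lambda$-modules on $Z$. Let $U\subset U'$ be non-empty smooth open subsets. Then $H^*(\cL^{U'}Z,F)\to H^*(\cL^UZ,F)$ is bijective.
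\end{prop}
\begin{proof}
Choose derivations $\xi_1,\dots,\xi_m$ of $\mathcal O(Z)$ that span the tangent space at every smooth point. Let $\ab^{mc}$ be the space of $m$-tuples $u$ of polynomials in $t$ of degree $<c$. The formula
\[
a(u,\gamma)^*h=\sum_{i\ge0}\frac{t^i}{i!}\,\gamma^*\Big(\big(\textstyle\sum_ju_j\xi_j\big)^ih\Big)
\]
defines a $Z$-morphism $a:\ab^{mc}\times\cL Z\to\cL Z$ with $a(0,\gamma)=\gamma$.

Let $\gamma$ be a non-degenerate arc over an algebraically closed field $k$, and let $h\ne0$. We claim that the closed set $\{u:a(u,\gamma)^*h=0\}$ has codimension at least $c$. The formal map $y\mapsto\exp(\sum y_j\xi_j)\gamma$ is a submersion at the smooth $k(\!(t)\!)$-point $\gamma$. Hence $a(u,\gamma)^*h$ is a non-zero restricted power series in $u_1,\dots,u_m$ over $k[\![t]\!]$. Expand it in $u_m$ and choose a non-zero coefficient. By induction on $m$, this coefficient vanishes in codimension at least $c$. Where it does not vanish, Weierstrass preparation leaves finitely many values of $u_m$. This proves the claim.

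For non-empty smooth open sets $U_1,U_2$, put
\[
\Omega=\{(u,\gamma):\gamma\in\cL^{U_1}Z,\ a(u,\gamma)\in\cL^{U_2}Z\}.
\]
By the claim and Lemma~\ref{purity}, the projection $\Omega\to\cL^{U_1}Z$ induces a bijection on $H^i$ for $i\le2c-2$. So $a$ defines a map $H^i(\cL^{U_2}Z,F)\to H^i(\cL^{U_1}Z,F)$. These maps commute with restriction in both variables. For $U_1=U_2$, the section $u=0$ shows that the map is the identity. Therefore the map attached to $(U_1,U_2)=(U',U)$ is inverse to restriction. Since $c$ is arbitrary, the proposition follows.
\end{proof}

\subsection{From power series to polynomials}
We use Braden's theorem in the following form \cite{Br,Ri}. Let $\mathbb G_m$ act on an affine scheme $A$ of finite type, with fixed locus $A^0$, attractor $A^+$ and repeller $A^-$. For an equivariant constructible sheaf $F$, restriction to $A^-$ is an isomorphism
\begin{equation}\label{braden}
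R\Gamma_{A^+}(A,F)\xrightarrow{\ \sim\ }R\Gamma_{A^0}(A^-,F).
\end{equation}

Let $Y\subset X\times\PP^N$ be closed. Let $\widehat Y\subset X\times\ab^{N+1}$ be the cone over $Y$, which contains the zero section $X$. An arc of $\widehat Y$ is a pair $(\gamma,\phi)$. Let $\cP(Y/X)\subset\cL\widehat Y$ be the open set where $\phi\neq0$. Let $\cP^{\le e}(Y/X)$ be the open set where $\phi\not\equiv0\bmod t^{e+1}$, and define $(\cL_m\widehat Y)^{\le e}$ in the same way for $m\ge e$.

\begin{prop}\label{hyp}
Assume $X$ affine, and let $F$ be constructible on $X$. For $m\gg e$, the maps
\[
P_e(Y/X)\longrightarrow\cP^{\le e}(Y/X)\longrightarrow(\cL_m\widehat Y)^{\le e}
\]
induce isomorphisms on cohomology with coefficients in $F$. Consequently
\[
H^i(\cP(Y/X),F)=\varprojlim_eH^i(P_e(Y/X),F).
\]
\end{prop}
\begin{proof}
Let $\mathbb G_m$ act on $A=\cL_m\widehat Y$ over $X$ by
\[
s\cdot(\gamma,\phi)=\big(\gamma(s^2t),\ s^{-2e-1}\phi(s^2t)\big).
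\]
Then $A^0=X$, and $A^+$ is defined by $\phi\equiv0\bmod t^{e+1}$. The repeller consists of the jets with $\gamma$ constant and $\deg\phi\le e$. Suppose that $Y$ is defined by forms of degree at most $D$ and that $m\ge eD$. Then such a jet satisfies the equations of $\widehat Y$ exactly, so $A^-\setminus A^0=P_e(Y/X)$.

The homotopy $(\gamma(st),s\phi(st))$, $s\in\ab^1$, contracts both $A$ and $A^-$ onto $X$. So $R\Gamma(A,F)=R\Gamma(A^-,F)$. Together with \eqref{braden}, this gives
\[
R\Gamma(A\setminus A^+,F)=R\Gamma(A^-\setminus A^0,F).
\]
Passing to the limit over $m$ proves the first assertion. The second follows by taking the limit over $e$. There is no $\varprojlim^1$ term because the groups are finite.
\end{proof}

\section{Spaces of rational maps}
\subsection{Towers}
A \emph{tower} is an increasing union $A=\bigcup A_e$ of schemes of finite type, each closed in the next. For a closed subtower $A'$, put $H^i(A,A')=\varprojlim H^i(A_e,A'_e;\Lambda)$. These are limits of finite groups, so the usual exact sequences hold. A map of pairs is an \emph{equivalence} if it induces an isomorphism on cohomology. For instance, $\CC[t]^r\setminus\{0\}$ is equivalent to a point.

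A tower over a scheme $S$ of finite type is \emph{tame} if each $A_e$ is a torsor under a split torus, possibly trivial, over a proper $S$-scheme.

\begin{lem}\label{fibre}
Let $(A,A')\to(B,B')$ be a map of pairs of tame towers over $S$. Assume that it is an equivalence on the fibres over every closed point. Then it induces an isomorphism on cohomology with coefficients in any constructible sheaf $F$ on $S$.
\end{lem}
\begin{proof}
Reindex so that the map preserves levels. Let $K_e$ be the cone of the induced map between the direct images on $S$ of the two pairs at level $e$. The complexes $K_e$ are constructible and uniformly bounded below. By tameness, their formation commutes with base change. An inverse system of finite groups with limit zero is pro-zero, so the stalks of $(\mathcal H^iK_e)_e$ at closed points are pro-zero.

Fix $i$ and $e$. The sets where $\mathcal H^iK_{e'}\to\mathcal H^iK_e$ is non-zero are constructible, decrease with $e'$, and have no common closed point. Since $\CC$ is uncountable, one of them is empty. Hence each system $(\mathcal H^iK_e)_e$ is pro-zero, and so is each system $(H^i(S,K_e))_e$.
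\end{proof}

By passing to the limit, the lemma also applies when $S$ is a tower.

\subsection{The groups $\Hr$}
Let $W$ be closed in $X\times\PP^{N_1}\times\dots\times\PP^{N_r}$. Let $P(W/X)$ be the tower of tuples $(x,\phi_1,\dots,\phi_r)$, where the $\phi_j$ are non-zero polynomial vectors defining a $\CC(t)$-point of $W_x$. It is tame over $X$. We write $P(W)$ when $X$ is a point.

Suppose that a projection forgetting some factors maps $W'$ to $W$. It induces a tame map $P(W'/X)\to P(W/X)$. If a $\CC(t)$-point of $W$ has exactly one lift to $W'$, the corresponding fibre is a product of copies of $\CC[t]\setminus\{0\}$. Apply Lemma~\ref{fibre} to graphs: the cohomology of $P(W/X)$ does not depend on the embedding, and it is functorial in $W$.

Let $P^c(W/X)$ be the closed subtower of constant maps. The tower of pairs consisting of a point $w\in W$ and a constant map with value $w$ maps properly and bijectively onto $P^c(W/X)$. It also maps to $W$ with acyclic fibres. Hence, for $F$ constructible on $X$,
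\begin{equation}\label{const}
H^*(P^c(W/X),F)=H^*(W,F).
\end{equation}

Call an extension of $\CC$ \emph{special} if it is $\CC$ or is isomorphic to $\CC(t)$. Call a point of a $\CC$-scheme special if its residue field is special. The \emph{centre} of $\phi\in P(W)(\CC)$ is the image of the map $\operatorname{Spec}\CC(t)\to W$. By Lüroth's theorem, the centres are exactly the special points. These are the closed points and the generic points of rational curves.

\begin{defi}
Let $W$ be a projective scheme over a special field $L$. Choose a morphism $\overline W\to C$ of projective $\CC$-schemes with generic fibre $W$, where $C$ is integral with function field $L$. Let $P^v(\overline W)\subset P(\overline W)$ be the subtower of maps whose centre is not in $W$. Put
\[
\Hr^*(W)=H^*\big(P(\overline W),P^v(\overline W)\big).
\]
\end{defi}

If $L=\CC$, then $P^v$ is empty and $\Hr^*(W)=H^*(P(W))$. Otherwise $P(\overline W/C)\to P(\overline W)$ is proper and injective with image $P^v(\overline W)$, which is therefore closed. Two models of $W$ are dominated by a third. So Lemma~\ref{fibre}, applied over $P(\overline W)$, shows that $\Hr^*(W)$ does not depend on the model and is functorial in $W$.

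\subsection{A criterion along rational curves}
\begin{defi}
A projective morphism $W'\to W$ is \emph{rat-acyclic} at a special point $\tau\in W$ if $\Hr^*(\tau)\to\Hr^*(W'_\tau)$ is bijective. Both groups are taken over the residue field of $\tau$. The morphism is rat-acyclic over a subset of $W$ if it is so at every special point of that subset. It is rat-acyclic if it is so over $W$.
\end{defi}

\begin{prop}\label{curves}
If $W'\to W$ is a rat-acyclic morphism of projective schemes over a special field, then $\Hr^*(W)\to\Hr^*(W')$ is bijective.
\end{prop}
\begin{proof}
Extend the morphism to models $\overline W'\to\overline W$, embedded so that it is a projection. Put $P^{-1}=P^v(\overline W)$. For $\delta\ge0$, let $P^\delta\subset P(\overline W)$ consist of $P^{-1}$, the constant maps, and the maps whose image is a curve of degree at most $\delta$. Each level of $P(\overline W)$ lies in some $P^\delta$.

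For $\delta>0$, let $C_\delta$ be the Chow variety of effective $1$-cycles of degree $\delta$ in $\overline W$. Put $C_0=\overline W$. Let $I_\delta\subset C_\delta\times P(\overline W)$ be the closed set of pairs $(c,\phi)$ such that $\phi$ maps into the support of $c$. The projections $I_\delta\to P(\overline W)$ are proper, so the $P^\delta$ are closed. It suffices to show that the inverse image of $(P^\delta,P^{\delta-1})$ in $P(\overline W')$ maps to this pair by an equivalence.

The map $I_\delta\to P^\delta$ is bijective over $P^\delta\setminus P^{\delta-1}$. So we may replace the pair by $(I_\delta,I'_\delta)$, where $I'_\delta$ is the inverse image of $P^{\delta-1}$, and likewise after pull-back to $P(\overline W')$. Both new pairs are tame over $C_\delta$.

Consider their fibres over a closed point $c$. If $c$ is the reduced closure of a special point $\tau\in W$, these fibres are the pairs that define $\Hr^*(\tau)$ and $\Hr^*(W'_\tau)$. For every other $c$, the fibres of $I_\delta$ and $I'_\delta$ coincide, and both relative groups vanish. Lemma~\ref{fibre} concludes.
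\end{proof}

\begin{cor}\label{compose}
Let $Z\to Y\to X$ be projective morphisms and $\tau\in X$ a special point. Assume that $Z\to Y$ is rat-acyclic over $Y_\tau$. Then $Z\to X$ is rat-acyclic at $\tau$ if and only if $Y\to X$ is. \qed
\end{cor}

Since $P(\PP^r\times C)=P(\PP^r)\times P(C)$ and $P(\PP^r)$ is acyclic, the blow-up of a smooth variety along a smooth centre is rat-acyclic.

\section{Acyclicity of rationally connected fibrations}
\subsection{Main statement and reductions}
In this subsection varieties are quasi-projective. A \emph{contraction} is a projective morphism $g:Y\to X$ of normal varieties with $g_*\mathcal O_Y=\mathcal O_X$.

\begin{thm}\label{fibration}
A contraction between varieties of klt type whose general fibre is rationally connected is rat-acyclic. This includes all birational contractions between such varieties.
\end{thm}

We reduce this to the following special case, proved in \S\ref{top} and \S\ref{analysis}.

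\begin{thm}\label{smooth}
If $V$ is smooth, projective and rationally connected, then $\Hr^*(V)=\Lambda$.
\end{thm}

A contraction $Y\to X$ is of \emph{Fano type} if there is a klt pair $(Y,B)$ with $-(K_Y+B)$ ample over $X$. We use the following results.
\begin{enumerate}
\item[(M1)] For a $\QQ$-factorial klt pair projective over a base, the minimal model program (MMP) with scaling terminates if the morphism is birational. If the log canonical divisor is not pseudo-effective over the base, it ends with a Mori fibre space. On a $\QQ$-factorial variety of Fano type over the base, every divisor has a terminating MMP, which preserves Fano type. A divisor of log discrepancy at most $1$ over a klt pair can be extracted, and no other, on a $\QQ$-factorial model \cite{BCHM}.
\item[(M2)] The base of a contraction of Fano type is of klt type \cite{Fu}.
\item[(M3)] The fibres of a contraction of Fano type are rationally chain connected. A rationally chain connected projective klt pair is rationally connected \cite{HM}.
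\item[(M4)] A variety fibred over a rationally connected base, with rationally connected general fibre, is rationally connected \cite{GHS}.
\end{enumerate}

We prove Theorem~\ref{fibration} by induction on the dimension $n$ of the source. The case $n=0$ is trivial. In the next two lemmas we assume the theorem in dimension less than $n$.

\begin{lem}\label{plt}
Let $(Y,E+B)$ be a $\QQ$-factorial plt pair of dimension $n$ with $\lfloor E+B\rfloor=E$. Every log resolution $h:Z\to Y$ is rat-acyclic over $E$.
\end{lem}
\begin{proof}
Let $\Delta$ be the sum of the strict transform of $E+B$ and all exceptional divisors. Then
\[
K_Z+\Delta=h^*(K_Y+E+B)+G,
\]
where $G\ge0$ is exceptional and contains every exceptional divisor. For small $\epsilon>0$, the boundary $\Delta-\epsilon G-\epsilon h^*E$ is klt and defines the same MMP over $Y$ as $\Delta$. Run it by (M1). It contracts $G$ by the negativity lemma, and so it ends with $Y$, because $Y$ is $\QQ$-factorial. All intermediate pairs $(Z_i,\Delta_i)$ are $\QQ$-factorial and dlt.

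Write one step as $Z_i\xrightarrow{c}T\xleftarrow{c^+}Z_{i+1}$, where $c^+$ is the identity in the divisorial case. By Corollary~\ref{compose}, it suffices to prove that $c$ and $c^+$ are rat-acyclic at every special point $\tau\in T$ above $E$. We may assume that $c$ is not an isomorphism over $\tau$.

Let $D$ be the pull-back of $E$ to $Z_i$. Every component $S$ of $D$ has coefficient $1$ in $\Delta_i$. Lower the other coefficients slightly and apply adjunction. We find that $S$ is normal, and that the first map of the Stein factorization $S\to\overline S\to T$ is of Fano type. By (M2), (M3) and induction, $\overline S$ is of klt type and $S\to\overline S$ is rat-acyclic.

The fibre $c^{-1}(\tau)$ lies in a single component $S$ of $D$. Indeed, a component that is negative on the contracted ray contains the whole exceptional locus. If there is no such component, then all components are trivial on the ray, because $D$ is. In that case any component that meets the connected fibre contains it. Since $c^{-1}(\tau)$ is geometrically connected, $\overline S$ has a single point above $\tau$, with the same residue field. So $c^{-1}(\tau)$ is a fibre of $S\to\overline S$, and $c$ is rat-acyclic at $\tau$.

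For a flip, the same argument places $(c^+)^{-1}(\tau)$ in the strict transform $S^+$ of some component $S$ of $D$. The variety $S^+$ is of klt type. As $c$ and $c^+$ are small, the Stein factorizations of $S\to T$ and $S^+\to T$ both pass through the normalization $\overline S$ of the common image. So $S^+\to\overline S$ is a birational contraction between varieties of klt type of dimension $n-1$. We conclude as before.
\end{proof}

\begin{lem}\label{fano}
Let $Y\to X$ be of Fano type with $\dim Y=n$, and let $Z\to Y$ be a resolution. Then $Z\to X$ is rat-acyclic at every special point $\tau$ other than the generic point of $X$.
\end{lem}
\begin{proof}
We shrink $X$ around $\tau$ freely. In particular $X$ is affine and the closure $\bar\tau$ is smooth. Let $(Y,B)$ be klt with $-(K_Y+B)$ ample.

We first construct a Kollár component. Take a log resolution $\nu:\widetilde Y\to Y$ of $(Y,B)$ and of the ideal of $\bar\tau$. This ideal pulls back to $\mathcal O(-D)$ with $-D$ nef, and we may assume that all components of $D$ dominate $\bar\tau$. Write $K_{\widetilde Y}+\Gamma=\nu^*(K_Y+B)$. For a suitable $\nu$, a small increase of $\Gamma$ along a simple normal crossing divisor makes $-(K_{\widetilde Y}+\Gamma)$ ample and keeps all coefficients below $1$. If the increase is general, there is $b>0$ such that exactly one component $E$ of $\Gamma+bD$ has coefficient $1$ and the others have smaller coefficients.

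Add a general effective $\QQ$-divisor equivalent to the ample class $-(K_{\widetilde Y}+\Gamma+bD)$, and push forward to $Y$. We obtain a log canonical pair $(Y,B_1)$ with $K_Y+B_1\sim_\QQ0$, whose only log canonical place is $E$.

Apply (M1) to the klt pair $(Y,(1-\epsilon)B_1+\epsilon B)$. This realizes $E$ on a $\QQ$-factorial model of Fano type over $X$. Run a $(-E)$-MMP over $X$. It cannot contract $E$. It ends with a model $Y'$ on which $-E$ is nef, since $-E$ is linearly equivalent to an effective divisor. The pair $(Y',E+B')$ crepant to $(Y,B_1)$ is plt.

A connected fibre of $Y'\to X$ that meets $E$ lies in $E$, because $-E$ is nef. Hence $Y'_\tau=E_\tau$ as sets. The variety $E$ is of klt type, and by (M3) the general fibre of the contraction $E\to\bar\tau$ is rationally connected. By induction, $Y'\to X$ is rat-acyclic at $\tau$.

Finally, blow up smooth centres in $Z$ until it becomes a log resolution of $(Y',E+B')$. Lemma~\ref{plt} and Corollary~\ref{compose} give the result.
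\end{proof}

\begin{proof}[Proof of Theorem~\ref{fibration}, assuming Theorem~\ref{smooth}]
Apply Lemma~\ref{fano} locally with $Y=X$. It shows that resolutions of $n$-dimensional varieties of klt type are rat-acyclic. By Corollary~\ref{compose}, the rat-acyclicity of a contraction $Y\to X$ is therefore unchanged when $Y$ is replaced by another birational model of klt type, projective over $X$. This settles the birational case.

Now let $\dim X<n$. After resolving and compactifying, we may assume that $X$ and $Y$ are smooth and projective. The $K_Y$-MMP over $X$ ends with a Mori fibre space $Y'\to Y_1$ over $X$. The variety $Y_1$ is of klt type, and $Y_1\to X$ is rat-acyclic by induction. By Lemma~\ref{fano}, $Y'\to Y_1$ is rat-acyclic except possibly at the generic point.

That point is special only when $Y_1$ is a point or $\PP^1$. Then $Y'$ is rationally connected by (M3) and (M4). So $\Hr^*(Y')=\Lambda$, by Theorem~\ref{smooth} and Proposition~\ref{curves} applied to a resolution. This settles the case of a point. If $Y_1=\PP^1$, it shows that $P(Y')\to P(\PP^1)$ is an equivalence. The map $P^v(Y')\to P^v(\PP^1)$ is also an equivalence, by Lemma~\ref{fibre} and rat-acyclicity at the closed points. The five lemma gives rat-acyclicity at the generic point.
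\end{proof}

\subsection{The smooth case}\label{top}
Fix a smooth rationally connected $V\subset\PP^N$. Put $M=\widehat V\setminus\{0\}$ and choose $v\in M$. In this subsection and the next we use the classical topology. The variety $V$ is simply connected, and a very free rational curve passes through each of its points \cite{Ca,KMM}. In particular, every loop in $M$ is homotopic to a loop in $\CC^*v$.

We shall contract a family of polynomial maps through maps that are required to be holomorphic only near their zeros.

\begin{defi}
Let $Q$ be a compact polyhedron and $\Omega\subset\CC$ a product of two intervals. A \emph{family} on $\Omega$ over $Q$ is a continuous map $\phi:Q\times(\Omega\setminus S)\to\widehat V$, where $S$ is a finite set of interior points, with the following property. Near each $(p_0,z_0)\in Q\times\Omega$ we have $\phi=(z-z_0)^d\psi$, where $d\in\ZZ$, $d=0$ if $z_0\notin S$, the map $\psi$ is continuous, and one of the following holds:
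\begin{itemize}
\item[(N)] $\psi$ has no zero;
\item[(H)] $z_0$ is an interior point, and each $\psi(p,\cdot)$ is holomorphic and not identically zero.
\end{itemize}
We allow $S$ to be enlarged. A point is \emph{ordinary} if (N) holds there with $d=0$.
\end{defi}

The non-ordinary points form a closed set which is discrete in each fibre over $Q$. Families can be glued along segments of ordinary points. A \emph{homotopy} is a family over $Q\times[0,1]$, and we always make it stationary near both ends. The following statement is proved in \S\ref{analysis}.

\begin{prop}\label{key}
Let $R$ be a closed rectangle. Every family on $R$ equal to $v$ on $\partial R$ is homotopic to the constant $v$ through such families.
\end{prop}

\begin{lem}\label{rect}
Let $\sigma$ be a simplex and $\phi$ a family on $R$ over $\partial\sigma$. Let $h:\sigma\times\partial R\to M$ be continuous and agree with $\phi$ over $\partial\sigma$. Then some family on $R$ over $\sigma$ extends both $\phi$ and $h$.
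\end{lem}
\begin{proof}
Put the origin at the centre of $R$. The map $h$ is homotopic to $z^dv$ for some $d\in\ZZ$. After multiplying by $z^{-d}$, we may assume $d=0$. A family is ordinary in a collar of $\partial R$, so homotopies of boundary values lift to homotopies of families. This reduces us to $h=v$. If $\dim\sigma=0$, take the constant family. Otherwise apply Proposition~\ref{key} over $\partial\sigma$.
\end{proof}

In this lemma we always reparametrize $\sigma$, for $z$ away from $\partial R$, by a map collapsing a collar onto $\partial\sigma$. The extension then glues with any family already defined over a polyhedron to which $\sigma$ is attached.

\begin{lem}\label{band}
Let $\phi$ be a family on $[a,b]\times(-4\epsilon,4\epsilon)$ over $\partial\sigma$. Suppose its values on the two vertical sides are extended to a continuous map $h$ over $\sigma$, with values in $M$. Then some family on $[a,b]\times(-\epsilon,\epsilon)$ over $\sigma$ agrees with $\phi$ and $h$.
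\end{lem}
\begin{proof}
As $\sigma$ is contractible and $M$ is connected, $h$ extends to a continuous map $\psi$ from $\sigma\times[a,b]\times(-4\epsilon,4\epsilon)$ to $M$. Choose disjoint open intervals $J_0>J_1>\cdots$ in $(\epsilon,2\epsilon)$. Triangulate $\partial\sigma$ so finely that each $j$-simplex $\rho$ has a height $y_\rho\in J_j$ with $\phi$ ordinary on $\rho\times[a,b]\times\{y_\rho\}$.

By induction on $j$, apply Lemma~\ref{rect} to $\rho$ and $[a,b]\times[y_\rho,3\epsilon]$. As boundary values, use $\phi$ on the bottom side and $\psi$ on the other three. This is consistent with the previous steps, since the faces of $\rho$ were modified only at greater heights. Do the same in the lower half-plane.

We obtain a family over $\partial\sigma$ on $[a,b]\times[-3\epsilon,3\epsilon]$. It equals $\phi$ for $|y|\le\epsilon$ and $\psi$ on the boundary. Extend it over $\sigma$ by Lemma~\ref{rect}, and restrict to $|y|<\epsilon$.
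\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Fix $e$. Let $Q$ be the unit sphere of $P_e(V)(\CC)$, a compact polyhedron and a deformation retract. Consider the tautological family $\phi(p,z)=p(z)$.

Choose disjoint open intervals $J_0>J_1>\cdots$ in $(\frac12,1)$. Triangulate $Q$ so finely that each $j$-simplex $\sigma$ has a point $a_\sigma\in J_j$ with $\phi\ne0$ on $\sigma\times\{a_\sigma\}$. By induction on $j$, apply Lemma~\ref{band} to $\sigma$ and the interval $[a_\sigma,2]$, with side values $\phi$ and $v$. For some $\epsilon>0$ we obtain a family $\Phi$ on $(-1,2]\times(-\epsilon,\epsilon)$ over $Q$. It equals $\phi$ near $0$ and $v$ at $2$.

Choose a path $z(s)$ from $0$ to $2$ in this strip that avoids $S$. Let $O\subset Q\times[0,1)$ be the open set of $(p,s)$ such that (H) holds at $(p,z(s))$. It contains $Q\times\{0\}$ and the compact set where $\Phi(p,z(s))=0$. Let $r$ be a continuous function supported in $O$ and equal to $1$ on these two sets. Send $(p,s)$ to the Taylor series of
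\[
t\longmapsto\Phi\big(p,\ z(s)+r(p,s)\,t\big).
\]
This is a non-zero arc of $\widehat V$ whose coefficients are continuous in $(p,s)$. It equals $p$ for $s=0$ and $v$ for $s=1$.

By compactness, these arcs have order at most some $e'\ge e$. So for every $m\ge e'$ the composite
\[
Q\longrightarrow P_{e'}(V)(\CC)\longrightarrow(\cL_m\widehat V)^{\le e'}(\CC)
\]
is null-homotopic. For large $m$ the second map is an isomorphism on cohomology, by Proposition~\ref{hyp} and Artin's comparison theorem. Hence $\widetilde H^*(P_{e'}(V),\Lambda)\to\widetilde H^*(P_e(V),\Lambda)$ is zero, and $\Hr^*(V)=\Lambda$.
\end{proof}

\subsection{Making a family rational}\label{analysis}
The function $\bar z$ can be approximated in measure by sums of many simple poles with small residues. We use a non-linear version of this fact, with rational curves in place of poles.

\begin{lem}\label{teeth}
Every point of $M$ has a neighbourhood $U$ with holomorphic maps $s_k:U\times\CC\to\widehat V$, polynomial in the second variable $u$, such that $s_k(y,0)=y$ and the vector fields $\zeta_k=\partial_us_k(\cdot,0)$ form a frame on $U$.
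\end{lem}
\begin{proof}
Let $x\in M$. The map sending a rational curve to its $1$-jet at $0$ is smooth at very free curves. So there are very free curves through $[x]$ whose velocities form a basis of $T_{[x]}V$. Each moves in a holomorphic family $c_y$, for $y$ near $x$, with $c_y(0)=[y]$. Write $c_y$ as a polynomial vector with value $y$ at $0$. Complete the frame with $s(y,u)=(1+u)y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
We usually omit the parameter $p\in Q$. All constructions are continuous in $p$, and all estimates are uniform in $p$. We write $\db$ for $\partial/\partial\bar z$.

\smallskip
\emph{Step 1: preparation.} Centre $R$ at the origin. After a homotopy in a collar, there are concentric rectangles $R_1\Subset R_2\Subset R_3\Subset R_4\Subset R$ such that $\phi=v$ outside $R_1$, and such that $S$ and all non-ordinary points lie in the interior of $R_1$.

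We next arrange that (H) holds along $Q\times\{z_0\}$ for each $z_0\in S$. The parameters where it fails form a compact set, and near this set $\phi=(z-z_0)^d\psi$ with $\psi$ nowhere zero. Let $\alpha(p)$ be a cut-off equal to $1$ near this set and supported where such an expression holds. Let $\eta(z)$ be a cut-off equal to $1$ near $z_0$, with small support. Replace $\psi(z)$ by
\[
\psi\big(z-s\,\alpha(p)\eta(z)(z-z_0)\big),\qquad 0\le s\le1.
\]
For $s=1$ this is holomorphic near $z_0$ for all parameters.

By a further small homotopy in the ordinary locus, we make $\phi$ smooth in $z$, with all derivatives continuous in $(p,z)$. Choose a monic polynomial $q_0$ with roots in $S$ such that $q_0\phi$ is continuous and vanishes on $Q\times S$. Then $q_0\phi$ is holomorphic in $z$ near its zero set $Z$.

\smallskip
\emph{Step 2: a spray.} Choose polynomial vector fields $\xi_1,\dots,\xi_m$ on $\CC^{N+1}$ that are tangent to $\widehat V$, vanish at $0$, and span $TM$. Let $\Fl(x,w)$ be the time-one flow of $\sum w_i\xi_i$. Choose smooth functions $\eta'$ and $\eta''$ with $\eta'=1$ on $R_2$, $\eta'=0$ outside $R_3$, $\eta''=0$ on $R_1$, and $\eta''=1$ outside $R_2$. For $w=(w',w'')$ in a small closed ball $B\subset\CC^{2m}$, put
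\[
g(z,w)=\Fl\big(q_0^{-1}\Fl(q_0\phi,\ \eta'w'),\ \eta''w''\big).
\]
Then $g(z,0)=\phi(z)$. The map $g$ is holomorphic in $w$, takes values in $M$ away from $Z$, and does not depend on $z$ outside $R_3$.

There is a compact set $\Sigma\subset Q\times R_3$, disjoint from $Z$, outside which $q_0g$ is holomorphic in $z$. Let $\Sigma'$ be a compact neighbourhood of $\Sigma$ in the interior of $Q\times R_4$, disjoint from $Z$. On $\Sigma'$, the differential $\partial_wg(z,0)$ maps onto the tangent space of $M$. Let $E_z$ be the orthogonal complement of its kernel.

After shrinking $B$, the inverse function theorem gives, for $y\in M$ close to $g(z,w)$, a unique small $\beta(z,w,y)\in E_z$ with
\[
g(z,w+\beta(z,w,y))=y .
\]
It is smooth in $z$ and holomorphic in $(w,y)$. Its derivative $\theta$ in $y$ at $y=g(z,w)$ is a right inverse of $\partial_wg$. Put $\mu=\theta(\db g)$ on $\Sigma'$ and $\mu=0$ elsewhere. Then $\db g=\partial_wg\cdot\mu$.

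By Lemma~\ref{teeth} and a partition of unity, after shrinking $B$ again we can write
\begin{equation}\label{decomp}
\db g=\sum_{k=1}^Kc_k(z,w)\,\zeta_k(g).
\end{equation}
Here $\zeta_k$ comes from a map $s_k:U_k\times\CC\to\widehat V$ as in the lemma. The function $c_k$ is continuous, holomorphic in $w$, and supported in a compact subset of $\Sigma$ on which $g(z,B)\subset U_k$. We set $s_k(y,0)=y$ for all $y$.

\smallskip
\emph{Step 3: inserting poles.} Let $\chi(p,z)$ be a cut-off equal to $1$ near $\Sigma$ and supported in the interior of $\Sigma'$. Fix $K$ disjoint closed discs inside the unit square, numbered by $k$. Scale this picture by a small $\delta>0$ and repeat it periodically.

Let $\Delta$ be one of the resulting discs, with number $k$ and centre $z_0$. Let $\Delta'$ be the concentric disc of half the radius, and put $\chi_0=\chi(p,z_0)$. On $\Delta$, define
\begin{equation}\label{tooth}
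y(z,w)=s_k\Big(g\big(z-\chi_0(z-z_0),w\big),\ \frac{\delta^2c_k(z_0,w)}{\pi(z-z_0)}\Big).
\end{equation}
For small $\delta$, this is meromorphic in $z$. Indeed, either $\chi_0=1$ and the first argument does not depend on $z$, or $\Delta$ misses $\Sigma$ and $c_k=0$.

If $\chi_0=0$, then $y=g$ and we put $b=0$. Otherwise $\Delta$ lies in $\Sigma'$, and on $\Delta\setminus\Delta'$ we put $b=\kappa\cdot\beta(z,w,y(z,w))$. Here $\kappa$ is a fixed cut-off, rescaled to $\Delta$, equal to $1$ near $\Delta'$ and to $0$ near $\partial\Delta$. We have $b=O(\delta)$ and $\db b=O(1)$. For $w$ in a smaller ball $B'$, we also have $\partial_wb=O(\delta)$. Define
\[
(g',\mu')=
\begin{cases}
(y,\ 0)&\text{on }\Delta',\\
\big(g(z,w+b),\ (1+\partial_wb)^{-1}(\mu(z,w+b)+\db b)\big)&\text{on }\Delta\setminus\Delta',\\
(g,\ \mu)&\text{outside the discs.}
\end{cases}
\]
Then $g'$ is smooth away from its poles, and $\db g'=\partial_wg'\cdot\mu'$. The function $\mu'$ is holomorphic in $w$, supported in $\Sigma'$, and bounded independently of $\delta$.

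We claim that for every square $\square$ of the grid, uniformly in the square and in $w\in B'$,
\begin{equation}\label{mean}
\int_\square\mu'(z,w)=o(\delta^2).
\end{equation}
On $\partial\Delta'$, Taylor's formula gives
\[
b=\frac{\delta^2c_k\,\theta(\zeta_k)}{\pi(z-z_0)}-\chi_0\,\theta(\partial_zg)\,(z-z_0)-\mu\,\overline{(z-z_0)}+O(\delta^2),
\]
where the coefficients are evaluated at $(z_0,w)$ and we used $\chi\mu=\mu$. By Stokes' formula,
\[
\int_{\Delta\setminus\Delta'}\db b=-\frac1{2i}\oint_{\partial\Delta'}b\,dz
=-\delta^2c_k\,\theta(\zeta_k)+\operatorname{area}(\Delta')\,\mu+O(\delta^3).
\]
On the annulus, $\mu'=\mu+\db b+O(\delta)$. Sum over the $K$ discs of the square and use uniform continuity. We get
\[
\int_\square\mu'=\delta^2\Big(\mu-\sum_kc_k\,\theta(\zeta_k)\Big)+o(\delta^2).
\]
The bracket vanishes by \eqref{decomp}. This proves \eqref{mean}.

\smallskip
\emph{Step 4: correction.} Let $T$ be the Cauchy transform, so that $\db T=\mathrm{id}$. It is a compact operator from $L^\infty(R)$ to the Hölder space $C^{1/2}(R)$. As its kernel is integrable, it sends bounded weak-$*$ null sequences to norm null sequences. On a fixed small ball of $C^{1/2}(R,\CC^{2m})$, consider the holomorphic map
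\[
\mathcal T_\delta(a)=-T\big(\mu'(z,a(z))\big).
\]
A function $a$ in this ball varies by $O(\delta^{1/2})$ on each square. By \eqref{mean}, the bounded functions $\mu'(z,a(z))$ therefore have mean $o(1)$ on each square. Hence $\mathcal T_\delta\to0$ uniformly in $a$ and $p$ as $\delta\to0$.

By Cauchy's inequalities, for small $\delta$ the map $\mathcal T_\delta$ is a contraction of the ball of half the radius. Its fixed point $a$ is continuous in $p$ and as small as we wish. It extends to $\CC$, lies locally in $W^{1,2}$, tends to $0$ at infinity, and satisfies $\db a=-\mu'(z,a)$. In particular, $a$ is holomorphic near $Z$ and inside the discs $\Delta'$.

By the chain rule, $\phi'(z)=g'(z,a(z))$ is meromorphic on $\CC$. Its poles have bounded order and lie in a fixed finite subset of the interior of $R_4$. It tends to $v$ at infinity. So $\phi'=\psi/q$, where $q$ is a monic polynomial of some degree $e$, independent of $p$, and $\psi$ is a polynomial map to $\widehat V$ with leading term $vz^e$.

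\smallskip
\emph{Step 5: the homotopy.} We join $\phi$ to $\phi'$ in three stages. First, form $g'(z,0)$ with $c_k$ replaced by $0$ and $\chi_0$ by $s\chi_0$ in \eqref{tooth}, for $0\le s\le1$. This changes $\phi$ only at ordinary points. Second, keep $\chi_0$ and replace $c_k$ by $sc_k$. Third, take $g'(z,sa(z))$. In the last two stages (H) holds near $Z$ and inside the discs $\Delta'$, and all other points are ordinary. So these are homotopies of families.

Now put $\psi_s(z)=s^e\psi(z/s)$ and $q_s(z)=s^eq(z/s)$. The families $\psi_s/q$ join $\phi'$ to $z^ev/q$, and the families $q_sv/q$ join $z^ev/q$ to $v$.

It remains to restore the boundary condition. Outside $R_4$, the function $q_s/q$ has a logarithm that vanishes at infinity, and $\psi_s/q_s=\phi'(z/s)$ is close to $v$. So outside $R_4$ the whole homotopy has the form $\exp(\lambda)\,x$, where $\lambda$ and $x$ are continuous and $x$ lies in a small coordinate ball around $v$ in $M$. At both ends of the homotopy, $(\lambda,x)=(0,v)$. Contract $(\lambda,x)$ to $(0,v)$ by a cut-off in $R\setminus R_4$. This gives a homotopy equal to $v$ on $\partial R$.
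\end{proof}

\section{Étale cohomology of arc spaces}
\subsection{The comparison theorem}
\begin{proof}[Proof of Theorem~\ref{A}]
Assume first that $Y$ is smooth. Then $\widehat Y$ is a variety, smooth away from the zero section. Let $\cP^\bullet\subset\cP(Y/X)$ be the open set where $\gamma$ is non-degenerate. We have morphisms over $X$
\[
P(Y/X)\xrightarrow{\ i\ }\cP(Y/X)\xleftarrow{\ j\ }\cP^\bullet\xrightarrow{\ r\ }\Lb X .
\]
We show that each induces an isomorphism on cohomology with coefficients in $F$. By Mayer--Vietoris we may assume that $X$ is affine. For $i$ this is Proposition~\ref{hyp}. For $j$ it is Proposition~\ref{move} applied to $\widehat Y$.

Write the rational map $X\dashrightarrow\PP^N$ given by $f^{-1}$ as a vector $g$ of regular functions. Let $U\subset X$ be a dense smooth open set over which $f$ is an isomorphism and $g$ does not vanish. Put $\cP^U=r^{-1}(\cL^UX)$. By Proposition~\ref{move}, applied to $X$ and to $\widehat Y$, it suffices to treat $r:\cP^U\to\cL^UX$. This map has the section $\sigma(\gamma)=(\gamma,g(\gamma))$.

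Let $\ab^{2c}$ be the space of pairs $(u,u')$ of polynomials of degree $<c$. Since $\widehat Y$ is a line bundle over $U$, the formula
\[
(u,u',\gamma,\phi)\longmapsto\big(\gamma,\ u\phi+u'g(\gamma)\big)
\]
defines an $X$-morphism $\ab^{2c}\times\cP^U\to\cL\widehat Y$. Let $\Omega$ be the inverse image of $\cP^U$. Its complement has codimension at least $c$ in each fibre over $\cP^U$, because the equation $u\phi+u'g(\gamma)=0$ determines $u'$ from $u$.

By Lemma~\ref{purity}, the two sections $(u,u')=(1,0)$ and $(u,u')=(0,1)$ of $\Omega$ induce the same map on cohomology in degrees at most $2c-2$. So $\sigma r$ acts as the identity in these degrees. As $c$ is arbitrary, $r^*$ is bijective.

For $Y$ of klt type, choose a resolution $Z\to Y$. It is rat-acyclic by Theorem~\ref{fibration}. By Proposition~\ref{curves}, $P(Z_x)\to P(Y_x)$ is an equivalence for every closed point $x\in X$. Lemma~\ref{fibre} then gives $H^*(P(Y/X),F)=H^*(P(Z/X),F)$, and the smooth case applies.

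If $f$ contracts no rational curve, then $P(Y/X)=P^c(Y/X)$. The last assertion follows from \eqref{const}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Bk}]
By Mayer--Vietoris we may assume that $X$ is affine. Apply Theorem~\ref{A} with $Y=X$. All the maps in its proof are morphisms over $X$, so the resulting isomorphism is the pull-back.
\end{proof}

\subsection{Cones}
\begin{proof}[Proof of Theorem~\ref{C}]
Apply Proposition~\ref{move} to $\widehat V$, and Proposition~\ref{hyp} with $X$ a point. This gives
\[
H^*(\Lb\widehat V,\Lambda)=\Hr^*(V).
\]

(1) Let $T$ be a smooth projective model of the maximal rationally connected quotient. Choose a smooth $V'$ with a birational contraction to $V$ and a morphism to $T$ resolving the quotient map. Theorem~\ref{fibration} and Proposition~\ref{curves} give $\Hr^*(V)=\Hr^*(V')=\Hr^*(T)$.

(2) If $V$ is rationally connected, then $T$ is a point. Otherwise $m=\dim T$ is positive and $T$ is not uniruled \cite{GHS}. Choose $x\in T$ lying on no rational curve. The rational curves of bounded degree fill a closed set that misses $x$. So in each $P_e(T)$ a neighbourhood of $P_e(x)$ consists of constant maps. The class of $x$ therefore defines compatible classes with support in $P_e(x)$, and hence an element of $\Hr^{2m}(T)$. By \eqref{const}, its restriction to $P^c(T)$ is the class of $x$, which is not zero.

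(3) A K3 surface is not uniruled, so it has finitely many rational curves of each degree. It has infinitely many in total \cite{CGL}. Let $C$ run through their finite unions. By excision,
\[
H^3\big(P(V),P^c(V)\big)=\varprojlim_CH^3\big(P(C),P^c(C)\big).
\]
The restriction $\Hr^2(C)\to H^2(P^c(C))=H^2(C,\Lambda)$ is zero. Indeed, $H^2(C,\Lambda)$ is detected on the normalizations of the components, and $\Hr^2(\PP^1)=0$. So the infinite group $\varprojlim_CH^2(C,\Lambda)$ embeds in $H^3(P(V),P^c(V))$. The cohomology of $P^c(V)$ is finite by \eqref{const}. Hence $\Hr^3(V)$ is infinite.
\end{proof}

\begin{exa}
Let $X\subset\ab^4$ be the cone over a smooth surface $V$ of degree $d$. For $d\le3$, the scheme $\Lb X$ has the cohomology of a point. For $d=4$, its third cohomology group is infinite. For very general $V$ of degree $d\ge5$ there are no rational curves \cite{GXu}, and $\Lb X$ has the cohomology of $V$. In all cases $\cL X$ is acyclic.
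\end{exa}

\subsection{Remarks on the scope of the results}
Theorem~\ref{Bk} extends to constructible torsion sheaves by dévissage. It also holds over every algebraically closed field of characteristic zero, because the cohomology of each $\cL X^{\le d}$ is unchanged by an extension of algebraically closed fields.

Theorem~\ref{C}(3) shows that the bound on the contact order cannot be dropped from the finiteness theorem of \cite{B}, even for log canonical hypersurfaces. Theorem~\ref{Bk} shows that it can be dropped for klt singularities.

The proofs use characteristic zero, and in the klt case they give no explicit bound on how large $d$ and $d'$ must be. They concern coefficients pulled back from $X$, and do not construct the intersection complex discussed at the end of \cite{B}.

\end{document}
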